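\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}

\begin{document}

\title{Localization for Random Unitary Operators with Arbitrary Phase
Distribution in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study unitary Anderson models $U_\omega=D_\omega S$ on $l^2(\Z^d)$, with
$S$ a band unitary and $D_\omega$ a diagonal matrix of i.i.d.\ phases. We
show that an estimate at a single length scale implies Anderson and
dynamical localization. This holds in every dimension, in every part of the
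spectrum, and for every distribution which is not a point mass. No Wegner
estimate is assumed, and the only unique continuation needed is the bound
given by a three-term recursion. We deduce localization on the whole circle
at large disorder for all distributions without large atoms, localization
for Bernoulli phases at band edges and inside subcritical bands, and
stability of localization under weak perturbations of the distribution.
The criterion, the large disorder results and the stability theorem hold
for the self-adjoint Anderson model as well.
\end{abstract}

\section{Introduction}

The unitary Anderson model is the product $U_\omega=D_\omega S$ of a
deterministic unitary band matrix and a diagonal matrix of independent
random phases. Operators of this form arise as Floquet operators
\cite{bhj}, as CMV matrices, as quantum walks and as network models.
Hamza, Joye and Stolz \cite{hjs1} proved localization in dimension one at
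all disorders. In dimension $d\ge2$ localization is known at large disorder
and at band edges \cite{j,hjs2}, and there are similar results for network
models and quantum walks \cite{abj,jsw}.

These proofs average over a phase, and so need a distribution with an
absolutely continuous component. The case of singular distributions is
raised in \cite{hjs1}. On the line it can be approached with transfer
matrices, see \cite{hs} for Lyapunov exponents and \cite{b,z} for CMV
matrices with independent coefficients. We know of no result for $d\geq 2$.

The same difficulty is familiar for random Schr\"odinger operators. The
multiscale analysis \cite{fs,dk} and the fractional moment method \cite{am}
turn a finite volume estimate into localization at any energy, provided the
distribution is regular. H\"older continuity suffices \cite{ckm}. Without
regularity the Wegner estimate is missing. Bourgain and Kenig \cite{bk}
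found a substitute based on quantitative unique continuation, and proved
localization at the bottom of the spectrum of the continuum Bernoulli
model; see also \cite{gk}. On the lattice, the bottom of the spectrum was
treated by Ding and Smart \cite{ds} for $d=2$, by Li and Zhang \cite{lz} for
$d=3$, and recently by Li, Liu and Zhang \cite{llz} in all dimensions. Less
is known inside the spectrum. At large disorder, Imbrie \cite{i} proved
localization for the uniform distribution on a large number of equally
spaced values, and Li \cite{l} treated the symmetric Bernoulli model on
$\Z^2$ away from finitely many small intervals. To our knowledge, large
disorder localization has remained open even for general distributions
without atoms.

The goal of this paper is to remove the regularity hypothesis from the
multiscale analysis. Theorem~\ref{main} is a finite volume criterion which
is valid for every non-trivial distribution, in any dimension and at any
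point of the spectrum. Theorems~\ref{large}--\ref{stable} apply it to the
unitary Anderson model. Section~\ref{sa} gives the self-adjoint versions.
They extend the localization theorem of \cite{i} to all compactly supported
distributions without large atoms, and give a form of the theorem of
\cite{l} in every dimension.

The proof surrounds a resonant region by many concentric shells and reveals
the phases one shell at a time. We count the solutions which decay towards
the outside, measuring their error against their amplitude \emph{in the last
shell}. This count cannot increase across a non-resonant shell. It drops
with a probability which depends on the thickness of the shell, but not on
its radius or on how small the solutions have become. If consecutive length
scales are far enough apart, there are many more shells than resonances,
and all resonances disappear.

The use of one influential site at each distance from a resonance, located
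through the eigenvalue equation, is due to Imbrie \cite{i}; see \cite{lsz}
for related work on a hierarchical model. Counting eigenvalues under rank
one changes goes back to \cite{bk,ds,l}. The induction on scales and its
spectral consequences follow the pattern of \cite{fs,dk}. The new step is
Proposition~\ref{key}.

\section{The Model and Main Results}\label{model}

Let $d\ge1$. We write $|x|$ for the maximum norm on $\Z^d$,
$\Lambda_r(x)=\{y:|y-x|\le r\}$, and $1_X$ for the indicator of $X$. The
$l^2$ norm is $\|\cdot\|$, and $|\psi|_X=\max_{x\in X}|\psi(x)|$. Radii are
integers.

Let $S$ be a unitary operator on $l^2(\Z^d)$ of range $R\geq1$, that is,
$\bra x|S|y\ket=0$ for $|x-y|>R$. Let $\{\theta_x\}$ be i.i.d.\ on
$\T=\R/2\pi\Z$ with distribution $\nu$, and
\begin{equation}
U_\omega=D_\omega S,\qquad D_\omega=\mathrm{diag}\,\{e^{-i\theta_x}\}.
\end{equation}
We call $\nu$ \emph{non-trivial} if it is not a point mass.

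The standard example is the following. For $0<t<1$ put $\varphi=\arcsin t$.
On $l^2(\Z)$, let $U_e$ act on each pair of sites $(2k,2k+1)$, and $U_o$ on
each pair $(2k-1,2k)$, by
\[
\begin{pmatrix}\cos\varphi&\sin\varphi\\-\sin\varphi&\cos\varphi\end{pmatrix}
\quad\mbox{and}\quad
\begin{pmatrix}\cos\varphi&-\sin\varphi\\ \sin\varphi&\cos\varphi\end{pmatrix}
\]
respectively. Then $S(t)=U_eU_o$ is the five-diagonal matrix of \cite{hjs1},
and the model of \cite{j,hjs2} has $S=S_d(t)=S(t)^{\otimes d}$. Here $R=2$,
and small $t$ means large disorder. The spectrum of $S_d(t)$ is
$\{e^{i\lambda}:|\lambda|\le2d\varphi\}$, and almost surely
$\sigma(U_\omega)\supset e^{-ia}\sigma(S_d(t))$ for all $a\in\supp\nu$.

Let $I$ be a closed arc, possibly the whole circle, and $P_I$ the
corresponding spectral projection of $U_\omega$. We say that $U_\omega$ is
\emph{localized in $I$} if almost surely its spectrum in $I$ is pure point
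with exponentially decaying eigenfunctions, and if for every $s>0$
\begin{equation}\label{dyn}
\sup_{x,y}\ (1+|x-y|)^s\ \E\Big(\sup_{n\in\Z}
|\bra x|U_\omega^nP_I|y\ket|\Big)<\infty .
\end{equation}

For $|z|=1$ we work with
\begin{equation}
A=A_\omega(z)=D_\omega^{-1}(U_\omega-z)=S+\mathrm{diag}\,\{v_x\},
\qquad v_x=-ze^{i\theta_x},
\end{equation}
which acts on all functions $\psi:\Z^d\to\C$. Our hypotheses involve two
constants $0<\tau\le1/2$ and $q>0$.

\begin{itemize}
\item[(H1)] For all phases, all $z$ and all $r\ge1$, every $\psi$ supported in
a cube $\Lambda_r(x)$ satisfies $\|A\psi\|\ge\tau^r\|\psi\|$.
\item[(H2)] For all $a\in\T$,
$\ \nu\{\theta:|e^{i\theta}-e^{ia}|\ge\tau\}\ge q$.
\end{itemize}

Both remain true when $\tau$ is decreased. Every non-trivial $\nu$ satisfies
(H2) for some $\tau$ and $q$, and $S_d(t)$ satisfies (H1) for every $t$, see
Lemma~\ref{uc}.

A site $x$ is \emph{$(\ell,c)$-good} at $z$ if for all $\psi:\Z^d\to\C$
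\begin{equation}\label{good}
|\psi(x)|\le\tau^{c\ell}\,|\psi|_{\Lambda_\ell(x)}
+\tau^{-\sqrt\ell}\,|A\psi|_{\Lambda_\ell(x)} .
\end{equation}
Otherwise it is \emph{bad}. This depends only on the phases in
$\Lambda_\ell(x)$. It is a version without boundary conditions of the usual
notion of a regular, non-resonant box. Throughout,
\[
\alpha=4d+10,\qquad \beta=1/(16\alpha),\qquad K=3\alpha d .
\]

\begin{thm}\label{main}
There is $\ell_*=\ell_*(d,R,q)$ with the following property. Assume (H1) and
(H2), and let $I$ be a closed arc. Suppose that for one integer
$\ell\ge\ell_*$ and one $c\in[\ell^{-\beta},1]$,
\begin{equation}\label{init}
\P\big(x\mbox{ is not $(\ell,c)$-good at }z\big)\le\ell^{-K}
\quad\mbox{for all }x\in\Z^d,\ z\in I .
\end{equation}
Then $U_\omega$ is localized in $I$.
\end{thm}

\noindent{\bf Remarks:}\\
i) The scale $\ell_*$ does not depend on $\tau$. This is what allows us to
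let $t\to0$ for distributions with an arbitrarily poor modulus of
continuity.\\
ii) The operator $S$ need not be periodic. It must satisfy (H1), which
excludes compactly supported eigenfunctions.

\medskip

We give three applications. Let $p_c(d)$ be the threshold of nearest
neighbour site percolation on $\Z^d$.

\begin{thm}[large disorder]\label{large}
Let $S=S_d(t)$.
\begin{itemize}
\item[(i)] There is $p_*(d)>0$ such that, if all atoms of $\nu$ have mass less
than $p_*(d)$, then $U_\omega$ is localized on the whole circle for all
sufficiently small $t$.
\item[(ii)] Let $a$ be an isolated point of $\supp\nu$ with
$\nu(\{a\})<p_c(d)$. There is a finite set $\mathcal X\subset\R$ such that,
for every compact interval $\mathcal J$ disjoint from $\mathcal X$, $U_\omega$
is localized in $\{e^{-ia+itE}:E\in\mathcal J\}$ for all sufficiently small
$t$.
\end{itemize}
\end{thm}

Part (i) includes every distribution without atoms. Part (ii) includes both
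bands of the symmetric Bernoulli model on $\Z^2$, since $p_c(2)>1/2$
\cite{hi}, and the band of a subcritical Bernoulli impurity in any dimension.
We say nothing about the exceptional points $\mathcal X$, nor about the
interior of the band of a percolating atom, where extended states are
expected for $d\ge3$.

\begin{thm}[band edge]\label{edge}
Let $S=S_d(t)$ and let $\nu$ be non-trivial, with
$0\in\supp\nu\subset[0,\theta_M]$ and $4d\varphi+\theta_M<2\pi$. Then
$z_0=e^{2id\varphi}$ is an edge of the almost sure spectrum, and $U_\omega$
is localized in an arc centred at $z_0$.
\end{thm}

The last result shows that every regime of fractional moment decay is
inherited by all nearby distributions, however singular.

\begin{thm}[stability]\label{stable}
Let $S$ satisfy (H1) for some $\tau$, and let $\nu_0$ be non-trivial. Suppose
that for phases with distribution $\nu_0$ there are $0<s<1$ and $C,\mu>0$
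with
\begin{equation}\label{fm}
\E\,|\bra x|(U_\omega-(1-\eta)z)^{-1}|y\ket|^s\le Ce^{-\mu|x-y|}
\end{equation}
for all $x,y\in\Z^d$, $z\in I$ and $0<\eta<1/2$. Then $U_\omega$ is localized
in $I$ for every $\nu$ in a weak neighbourhood of $\nu_0$.
\end{thm}

For instance, if (\ref{fm}) holds for uniform phases, then localization
holds for phases uniformly distributed on the $n$-th roots of unity, for all
large $n$.

\section{Properties of the Model}\label{props}

\begin{lem}\label{uc}
$S_d(t)$ satisfies (H1) with $\tau=(t/4)^4$.
\end{lem}

\begin{proof}
Write $S_d(t)=(U_e\otimes1)(U_o\otimes S')$ with $S'=S_{d-1}(t)$, and put
\[
f=(U_e^*\otimes1)A\psi=(U_o\otimes S')\psi-z(U_e^*\otimes1)D_\omega^{-1}\psi .
\]
Let $\psi_n$ and $f_n$ be the restrictions to the hyperplane $x_1=n$. One of
$U_o,U_e^*$ couples $n$ to $n+1$ and the other couples it to $n-1$, in both
cases with a coefficient of modulus $t$. Since $S'$ and $D_\omega$ are
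unitary,
\[
t\|\psi_{n+1}\|\le2\|\psi_n\|+t\|\psi_{n-1}\|+\|f\| .
\]
If $\psi_n=0$ for $n\le n_0$, induction gives
$\|\psi_{n_0+j}\|\le(4/t)^j\|A\psi\|$. Summing over $1\le j\le 2r+1$ gives
$\|\psi\|\le(4/t)^{4r}\|A\psi\|$.
\end{proof}

\begin{lem}\label{basic}
(i) Assume (H1). For every $f$ on $\Lambda_r(x)$ there is $\phi$ with
$A\phi=f$ on $\Lambda_r(x)$ and $\|\phi\|\le\tau^{-r}\|f\|$.

(ii) Let $A,A'$ correspond to phases which differ only at $y$. Let
$\psi,\psi'$ be finitely supported, $f=A\psi$ and $f'=A'\psi'$. Then
\begin{equation}\label{green}
|v_y-v'_y|\,|\psi(y)|\,|\psi'(y)|\le
\sum_x\big(|f||\psi'|+|f'||\psi|+|f||f'|\big)(x).
\end{equation}
\end{lem}

\begin{proof}
(i) We have $A^*=-\bar zS^*AD_\omega$, so (H1) also holds for $A^*$. Thus
$T=1_{\Lambda_r(x)}A$ has an adjoint bounded below by $\tau^r$ on
$l^2(\Lambda_r(x))$. Take $\phi=T^*(TT^*)^{-1}f$.

(ii) Insert $S\psi=f-v\psi$ and $S\psi'=f'-v'\psi'$ in
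$\bra S\psi',S\psi\ket=\bra\psi',\psi\ket$. The terms without $f$ or $f'$
add up to $(\overline{v'_y}v_y-1)\overline{\psi'(y)}\psi(y)$, and
$|\overline{v'_y}v_y-1|=|v_y-v_y'|$.
\end{proof}

In the rest of this section and in Sections~\ref{proof} and \ref{keyproof}
we assume (H1) and (H2). We also use the obvious bounds
\begin{equation}\label{bd}
\|A\|\le1/\tau,\qquad |v_x-v_x'|\le1/\tau .
\end{equation}

Fix $z$, $\ell\ge2R$ and $c>0$; ``good'' will mean $(\ell,c)$-good at $z$.
Put
\[
h=\tau^{-\sqrt\ell},\qquad\gamma=\tau^{c\ell},\qquad\varepsilon=h^{-30}.
\]
Fix a centre $y_0$, a radius $r>\ell$ and an integer $N\geq 1$, and define
cubes, shells and amplitudes by
\[
B_j=\Lambda_{r+j\ell}(y_0),\qquad \Sigma_j=B_j\setminus B_{j-1},\qquad
a_j(\psi)=\|1_{\Sigma_j}\psi\| .
\]
We assume
\begin{equation}\label{size}
h\ge100/\tau,\qquad h\ge|B_N|,\qquad\gamma\le h^{-60}.
\end{equation}
In particular $(2\ell+1)^d\le h$. Hence, if a given $\psi$ satisfies
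(\ref{good}) at all sites of a set $X$, and $X^+$ is the
$\ell$-neighbourhood of $X$, then
\begin{equation}\label{sum}
\|1_X\psi\|\le h\gamma\,\|1_{X^+}\psi\|+h^2\,\|1_{X^+}A\psi\| .
\end{equation}

For $j\geq0$, let $\mathcal E_j$ be the space of functions supported in $B_j$
which solve $A\psi=0$ exactly on $B_{j-1}$. A subspace of $\mathcal E_j$ is
\emph{resonant at level $j$} if all its elements satisfy
\begin{equation}\label{res}
\|A\psi\|\le\varepsilon\,a_j(\psi).
\end{equation}
Let $n_j$ be the largest dimension of such a subspace. It depends only on
the phases in $B_j$, and the sets $\{n_j\ge m\}$ are closed. By (H1), a
non-zero element of a resonant subspace has $a_j(\psi)>0$.

\begin{lem}\label{count}
The number $n_0$ is at most the number of bad sites in $B_0$.
\end{lem}

\begin{proof}
Let $\psi$ belong to a subspace resonant at level $0$ and vanish at all bad
sites. Taking $X=\supp\psi$ in (\ref{sum}) gives
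$\|\psi\|\le(h\gamma+h^2\varepsilon)\|\psi\|$, so $\psi=0$.
\end{proof}

The next statement takes the place of the Wegner estimate. It is proved in
Section~\ref{keyproof}.

\begin{prop}\label{key}
Assume (\ref{size}). For every $m\ge0$, the probability that all sites of
$B_N\setminus B_0$ are good, $n_0\le m$ and $n_N\ge1$ is at most
\[
2^m\exp\Big(-\frac{qN}{4(2\ell+1)^d}\Big).
\]
\end{prop}

\section{Proof of Theorem \ref{main}}\label{proof}

We first propagate (\ref{init}) to all scales at fixed $z$. We then pass to
all $z\in I$ at once, and finally draw the spectral conclusions. All
conditions on $\ell_*$ below involve only $d$, $R$ and $q$, because
$h\ge2^{\sqrt\ell}$.

\begin{lem}\label{step}
Let $\ell\ge\ell_*$, $\ell^{-\beta}\le c\le1$, $L=\ell^\alpha$ and
$c'=c(1-1/\ell)$. Fix $z$ and suppose that each site fails to be
$(\ell,c)$-good with probability at most $p$. Then each site fails to be
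$(L,c')$-good with probability at most
\begin{equation}\label{rec}
(\ell^{\alpha d+1}p)^{4\alpha}+e^{-\ell/2}.
\end{equation}
\end{lem}

\begin{proof}
Put
\[
J=4\alpha-1,\quad m=J(4\ell+1)^d,\quad N=\ell^{2d+2},\quad
\rho=\ell^{2d+4},\quad Q=\lceil20/c\rceil+4 .
\]
Since $Q\le25\ell^\beta$ and $(2J+1)\beta<1/2$, we have $Q^{2J+1}\le\ell$ for
$\ell_*$ large. So the radii $r_i=N\ell Q^i$, $0\le i\le2J+1$, are at most
$\rho$. For $\ell_*$ large we also have $(2L+1)^d\le h$, and (\ref{size})
holds for $r=r_i$.

Fix $x$. We discard two events. The first is that $\Lambda_L(x)$ contains
$J+1$ bad sites at mutual distances greater than $2\ell$. By independence
its probability is at most the first term of (\ref{rec}). The second is that
the event of Proposition~\ref{key} occurs for some centre
$y_0\in\Lambda_L(x)$ and some $r=r_i$, $i\le2J$. For each choice the
probability is at most $e^{-\ell}$, because $qN/(2\ell+1)^d$ is of order
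$\ell^{d+2}$ while $m$ is of order $\ell^d$. The union has probability at
most $e^{-\ell/2}$.

Outside these events, the bad sites of $\Lambda_L(x)$ are covered by $J$
cubes of radius $2\ell$. We show that $x$ is then $(L,c')$-good.

\emph{Step 1.} We claim that for all $y\in\Lambda_{L-\rho}(x)$ and all
$\psi$,
\begin{equation}\label{half}
|\psi(y)|\le\tfrac12|\psi|_{\Lambda_\rho(y)}
+2\tau^{-2\rho}|A\psi|_{\Lambda_\rho(y)} .
\end{equation}
Each of the $J$ cubes meets at most two of the $2J+1$ annuli
$\Lambda_{r_{i+1}}(y)\setminus\Lambda_{r_i}(y)$. So there is $r=r_i$ such
that all sites of $\Lambda_{Qr}(y)\setminus\Lambda_r(y)$ are good. Use the
shells with this $r$ and with centre $y$. Then $B_N\subset\Lambda_{2r}(y)$,
and $\Lambda_{Qr}(y)=B_{j_*}$ with $j_*=(Q-1)r/\ell$. By Lemma~\ref{count},
$n_0\le m$. As the second event has been discarded, $n_N=0$.

By Lemma~\ref{basic}(i) we can write $\psi=\psi_0+\phi$, where $A\psi_0=0$ on
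$B_{j_*}$ and
\begin{equation}\label{phi}
\|\phi\|\le\tau^{-2\rho}|A\psi|_{\Lambda_\rho(y)} .
\end{equation}
Write $a_j=a_j(\psi_0)$. The function $1_{B_N}\psi_0$ belongs to
$\mathcal E_N$. Since $\ell\ge2R$, its image under $A$ has norm at most
$a_{N+1}/\tau$. From $n_N=0$ and from (H1) we get, respectively,
\begin{equation}\label{two}
a_N\le\frac{a_{N+1}}{\varepsilon\tau}\le h^{31}a_{N+1},\qquad
|\psi_0(y)|\le\tau^{-2r-1}a_{N+1}.
\end{equation}
For $N<j<j_*$, (\ref{sum}) gives $a_j\le h\gamma(a_{j-1}+a_j+a_{j+1})$. If
$a_{j-1}\le h^{31}a_j$, this implies
$a_j\le2h\gamma\,a_{j+1}\le\gamma^{1/2}a_{j+1}$. By (\ref{two}) and
induction, the last inequality holds for all $N<j<j_*$. There are at least
$(Q-3)r/\ell$ such $j$, and $c(Q-3)\ge20$. Therefore
\[
|\psi_0(y)|\le\tau^{-2r-1}\tau^{10r}a_{j_*}
\le\tau^{7r}h\,|\psi_0|_{B_{j_*}}\le\tfrac12|\psi_0|_{B_{j_*}} .
\]
Together with (\ref{phi}) this proves (\ref{half}).

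\emph{Step 2.} Given $\psi$, let $M(u)=|\psi|_{\Lambda_u(x)}$ and
$\delta=4\tau^{-2\rho}|A\psi|_{\Lambda_L(x)}$. Consider the multiples $u$ of
$\ell$ in $[0,L-\rho]$. Call $u$ spoiled if some bad $y$ has
$u-\rho<|y-x|\le u$. At most $J(\rho/\ell+5)$ values are spoiled.

Let $u$ be unspoiled and let $M(u)$ be attained at $y$. If $y$ is good,
(\ref{good}) gives $M(u)\le\gamma M(u+\ell)+\delta$. If $y$ is bad, then
$\Lambda_\rho(y)\subset\Lambda_u(x)$ and (\ref{half}) gives $M(u)\le\delta$.
For spoiled $u$ we use $M(u)\le M(u+\ell)$. Iterating,
\[
|\psi(x)|\le\gamma^nM(L)+2\delta,\qquad
n\ell\ge L-\rho-J(\rho+5\ell)\ge L(1-1/\ell).
\]
Since $8\tau^{-2\rho}\le\tau^{-\sqrt L}$, the site $x$ is $(L,c')$-good.
\end{proof}

Let $\ell_0=\ell$, $\ell_{k+1}=\ell_k^\alpha$, $c_0=c$ and
$c_{k+1}=c_k(1-1/\ell_k)$. For $\ell_*$ large, $c_k\ge c/2$ and
$c_k\ge\ell_k^{-\beta}$. We claim that for all $k$, $x$ and $z\in I$,
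\begin{equation}\label{allk}
\P\big(x\mbox{ is not $(\ell_k,c_k)$-good at }z\big)\le p_k:=\ell_k^{-2^kK}.
\end{equation}
For $k=0$ this is (\ref{init}). With $p=p_k$, the first term of (\ref{rec})
is at most $p_{k+1}/2$ because $K\ge2\alpha d+3$. So is the second, because
$2^k\le\log\ell_k$. This proves (\ref{allk}).

The passage to all $z\in I$ normally uses the Wegner estimate a second time.
We use instead that the bad values of $z$ form a union of few arcs; compare
the elimination of the energy in \cite{bg,ch}. Put
$\gamma_k=\tau^{c\ell_k/2}$ and $\kappa_k=(2\ell_k+2R+1)^d$. Let $M_x(z)$ be
the Hermitian matrix on $l^2(\Lambda_{\ell_k+R}(x))$ with quadratic form
\[
3\gamma_k^2\|\psi\|^2+3\tau^{-2\sqrt{\ell_k}}
\|1_{\Lambda_{\ell_k}(x)}A_\omega(z)\psi\|^2-|\psi(x)|^2 .
\]
Let $\mathcal B^k_x$ be the closed set of $z\in I$ at which $M_x(z)$ is not
positive definite. It depends only on the phases in $\Lambda_{\ell_k}(x)$.
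If $x$ is $(\ell_k,c_k)$-good at $z$, then $z\notin\mathcal B_x^k$. If
$z\in I\setminus\mathcal B^k_x$ and $A_\omega(z)\psi=0$, then
\begin{equation}\label{decay}
|\psi(x)|\le2\gamma_k\|1_{\Lambda_{\ell_k+R}(x)}\psi\| .
\end{equation}

\begin{lem}\label{pair}
If $|x-y|>2\ell_k$, then
$\P(\mathcal B^k_x\cap\mathcal B^k_y\ne\emptyset)\le6\kappa_kp_k$.
\end{lem}

\begin{proof}
On the circle, $\det M_x(z)$ is a trigonometric polynomial of degree at most
$\kappa_k$. Let $Z_x$ consist of the initial point of $I$ and, unless this
polynomial vanishes identically, of its zeros in $I$. Then
$|Z_x|\le3\kappa_k$.

Suppose that $\mathcal B^k_x\cap\mathcal B^k_y$ is non-empty and let $z$ be
its first point. If $z$ is not the initial point of $I$, it is a limit of
points outside one of the two sets, say $\mathcal B^k_x$. Then $M_x(z)$ is
non-negative and singular, and $\det M_x\not\equiv0$. In all cases $z$ lies
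in $Z_x\cap\mathcal B^k_y$ or in $Z_y\cap\mathcal B^k_x$. The set $Z_x$ is
independent of $\mathcal B_y^k$, and $Z_y$ of $\mathcal B^k_x$. Now apply
(\ref{allk}) at the points of $Z_x$ and $Z_y$.
\end{proof}

We need Sh'nol's theorem: for spectrally almost every $z$, the equation
$U_\omega\psi=z\psi$ has a non-zero polynomially bounded solution. To recall
why, let $\mu_{xy}$ be the spectral measures, $w(x)=(1+|x|)^{-d-1}$ and
$\bar\mu=\sum_xw(x)\mu_{xx}$. For $\bar\mu$-almost every $z$ the kernel
$d\mu_{xy}/d\bar\mu$ is non-zero and bounded by $(w(x)w(y))^{-1/2}$. Its
columns solve the equation because the range is finite.

By Lemma~\ref{pair} and the Borel--Cantelli lemma, almost surely the
following holds for every $x_0$ and all large $k$:
\begin{equation}\label{bc}
\mathcal B^k_{x_0}\cap\mathcal B^k_y=\emptyset\quad\mbox{whenever}\quad
2\ell_k<|y-x_0|\le6\ell_{k+1}.
\end{equation}
Let $z\in I$ and let $\psi$ be a polynomially bounded solution with
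$\psi(x_0)\neq0$. By (\ref{decay}), $z\in\mathcal B^k_{x_0}$ for all large
$k$. So (\ref{decay}) applies at each $y$ in (\ref{bc}), and for large $k$ it
gives $|\psi(y)|\le\tau^{c\ell_k/4}|\psi|_{\Lambda_{\ell_k+R}(y)}$. If
$u=|y-x_0|\in(4\ell_k,4\ell_{k+1}]$, we can iterate this
$\lfloor u/(3\ell_k)\rfloor\ge u/(6\ell_k)$ times. Hence
\[
|\psi(y)|\le\tau^{cu/24}|\psi|_{\Lambda_{2u}(x_0)} ,
\]
and $\psi$ decays exponentially. Spectrally almost every $z\in I$ is
therefore an eigenvalue. There are only countably many eigenvalues, so the
spectrum in $I$ is pure point, and all its eigenfunctions decay
exponentially.

For (\ref{dyn}), let $\{\phi_n\}$ be an orthonormal eigenbasis of the range
of $P_I$. The supremum inside the expectation is at most
$\sum_n|\phi_n(x)||\phi_n(y)|\le1$. Let $2\ell_k<|x-y|\le2\ell_{k+1}$. If
$\mathcal B_x^k\cap\mathcal B_y^k=\emptyset$, each $\phi_n$ satisfies
(\ref{decay}) at $x$ or at $y$. By the Cauchy--Schwarz and Bessel
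inequalities the sum is then at most $4\gamma_k\sqrt{\kappa_k}$. Its
expectation is thus at most $4\gamma_k\sqrt{\kappa_k}+6\kappa_kp_k$, which
decays faster than any power of $\ell_{k+1}$. This proves
Theorem~\ref{main}. \qed

\section{Proofs of Theorems \ref{large}, \ref{edge} and \ref{stable}}
\label{appl}

In each case we verify (\ref{init}).

\medskip\noindent{\bf Proof of Theorem \ref{large}:}
Take $t\le1/4$ and $\tau=(t/4)^4$, so that $\tau\ge t^8$. Constants $C$ do
not depend on $t$. The rows of $S_d(t)-1$ have $l^1$ norm at most $Ct$. So
at any site $y$ with $|1-ze^{i\theta_y}|\ge\delta$,
\begin{equation}\label{nonres}
|\psi(y)|\le\delta^{-1}\big(Ct\,|\psi|_{\Lambda_2(y)}+|A\psi(y)|\big).
\end{equation}

(i) Let $q=1/2$ and $c=1/40$. Fix $\ell\ge\ell_*(d,2,1/2)$ with
$\ell^{-\beta}\le c$, and put $p_*(d)=(2\ell+1)^{-d}\ell^{-K}$. If all atoms
have mass less than $p_*$, compactness gives $\delta>0$ such that
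$\nu\{|1-ze^{i\theta}|<\delta\}\le p_*$ for all $z$. Thus (H2) holds once
$\tau\le\delta$.

With probability at least $1-\ell^{-K}$, (\ref{nonres}) holds throughout
$\Lambda_\ell(x)$. For small $t$ we have $Ct/\delta\le\sqrt t$, and
$\lfloor\ell/2\rfloor$ iterations give
\[
|\psi(x)|\le t^{\ell/5}|\psi|_{\Lambda_\ell(x)}
+2\delta^{-1}|A\psi|_{\Lambda_\ell(x)} .
\]
As $t^{\ell/5}\le\tau^{\ell/40}$, the site $x$ is $(\ell,c)$-good for small
$t$.

(ii) For small $t$, (H2) holds with $q=\min(\nu(\{a\}),1-\nu(\{a\}))$. Write
$S_d(t)=1+itT+O(t^2)$, where $T$ is self-adjoint, periodic, and couples
nearest neighbours only. Call the connected components of
$\{y:\theta_y=a\}$ clusters. Below $p_c$, the diameter of the cluster of a
given site has an exponential tail \cite{m,ab}. So we can fix $\ell\ge\ell_*$
such that, with $n=\lfloor\ell^{\beta/2}\rfloor$, we have
$c:=1/(32(n+3))\ge\ell^{-\beta}$, and with probability at least
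$1-\ell^{-K}$ all clusters meeting $\Lambda_\ell(x)$ have diameter at most
$n$. Let $\mathcal X$ be the set of eigenvalues of the restrictions of $T$ to
connected sets of diameter at most $n$. It is finite by periodicity.

Let $z=e^{-ia+itE}$ with $E\in\mathcal J$. For small $t$, (\ref{nonres})
holds with a fixed $\delta$ at all sites outside the clusters. In the rows of
a cluster, $A=it(T-E)+O(t^2)$, and the restriction of $T-E$ to the cluster
has an inverse bounded uniformly in $E\in\mathcal J$. We invert it and use
(\ref{nonres}) at the sites adjacent to the cluster. This gives, for every
$y\in\Lambda_\ell(x)$,
\[
|\psi(y)|\le Ct\,|\psi|_{\Lambda_{n+3}(y)}
+Ct^{-1}|A\psi|_{\Lambda_{n+3}(y)} .
\]
For small $t$ we have $Ct\le\sqrt t$ and $2C/t\le\tau^{-\sqrt\ell}$. Iterating
$\lfloor\ell/(n+3)\rfloor\ge\ell/(2n+6)$ times shows that $x$ is
$(\ell,c)$-good. \qed

\medskip

For the band edge, write $\Gamma(w)=\{e^{-i\lambda}:0\le\lambda\le w\}$.

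\begin{lem}\label{arcs}
Let $W_1,W_2$ be unitary with $\sigma(W_i)\subset\Gamma(w_i)$, where $w_i>0$
and $w_1+w_2<2\pi$. Then $\sigma(W_1W_2)\subset\Gamma(w_1+w_2)$, and for unit
vectors $\psi$,
\[
\|(W_1-1)\psi\|^2+\|(W_2-1)\psi\|^2\le C(w_1,w_2)\,\|(W_1W_2-1)\psi\| .
\]
\end{lem}

\begin{proof}
For $|\zeta|=1$ we have $\|(W_1W_2-\zeta)\psi\|=\|(W_2-\zeta W_1^*)\psi\|$.
If $\zeta\notin\Gamma(w_1+w_2)$, the spectra of $W_2$ and $\zeta W_1^*$ lie
in disjoint closed arcs. Their numerical ranges are then at positive
distance, which proves the first claim.

For $\zeta=1$ the two arcs meet only at $1$. Let $g$ be the signed distance
to a line through $1$ and through a point of the circle outside both arcs.
With the right sign, $g(u)\ge|u-1|^2/C$ on $\Gamma(w_2)$, and
$-g(u)\ge|u-1|^2/C$ on the conjugate of $\Gamma(w_1)$. Since $g$ is affine,
the spectral theorem bounds the left side of the inequality by $C$ times
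$g(\bra\psi,W_2\psi\ket)-g(\bra\psi,W_1^*\psi\ket)\le\|(W_2-W_1^*)\psi\|$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{edge}:}
Fix $\tau$ and $q$ such that (H1) and (H2) hold. Constants do not depend on
$\ell$. The operator $z_0^{-1}U_\omega$ is the product of $D_\omega$, with
spectrum in $\Gamma(\theta_M)$, and of $2d$ factors $e^{-i\varphi}U_e$,
$e^{-i\varphi}U_o$, each acting in one coordinate and with spectrum in
$\Gamma(2\varphi)$. By Lemma~\ref{arcs} its spectrum lies in
$\Gamma(4d\varphi+\theta_M)$, so $z_0$ is an edge. Applied repeatedly, the
lemma also gives
\[
\|(W-1)\psi\|\le C\|A(z_0)\psi\|^{\kappa},\qquad \kappa=4^{-d},
\]
for each factor $W$ and each unit vector $\psi$.

The eigenvectors of a rotation block have two entries of equal modulus, and
each nearest neighbour bond carries a block of one of the factors. Choose
$\theta_0>0$ with $\nu([\theta_0,\theta_M])>0$ and let
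$X=\{y:\theta_y\ge\theta_0\}$. With $\nabla$ the lattice gradient, we obtain
\[
\big\|\nabla|\psi|\big\|+\|1_X\psi\|\le C\|A(z_0)\psi\|^\kappa .
\]
For large $\ell$, with probability at least $1-\ell^{-K}$, each site of
$\Lambda_\ell(x)$ is within distance $\log^2\ell$ of $X$. Joining each site
to $X$ by a short path shows that the left side is then at least
$(\log\ell)^{-C}$ for unit vectors supported in $\Lambda_\ell(x)$. So there
is $\eta=(\log\ell)^{-C'}$ such that $\|A(z)\phi\|\ge\eta\|\phi\|$ for all
$\phi$ supported in $\Lambda_\ell(x)$ and all $|z-z_0|\le\eta$.

Given $\psi$, let $\phi=1_{\Lambda_{\ell-2}(x)}\psi$ and
$g(y)=e^{-\mu|y-x|}$. We have $\|[A,g]\phi\|\le C\mu\|g\phi\|$. With
$\mu=\eta/(2C)$ it follows that $\eta\|g\phi\|\le2\|gA\phi\|$. Since
$A\phi=A\psi$ on $\Lambda_{\ell-4}(x)$,
\[
|\psi(x)|\le C\eta^{-1}\ell^d\big(e^{-\mu\ell}|\psi|_{\Lambda_\ell(x)}
+|A\psi|_{\Lambda_\ell(x)}\big).
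\]
For large $\ell$, this says that $x$ is $(\ell,\ell^{-\beta})$-good. \qed

\medskip\noindent{\bf Proof of Theorem \ref{stable}:}
Choose $\tau$ and $q$ so that (H1) holds and $\nu_0$ satisfies (H2) with
$2\tau$ and $2q$. We may assume $\mu\le1$. Let the phases have distribution
$\nu_0$, and put $\eta=e^{-\ell}$, $G=(U_\omega-(1-\eta)z)^{-1}$ and
$\chi=1_{\Lambda_{\ell-R}(x)}$. For any $\psi$,
\[
\psi(x)=\bra x|G\big(\chi(U_\omega-z)\psi+[U_\omega,\chi]\psi
+\eta z\chi\psi\big)\ket .
\]
The commutator term is supported in
$\Lambda_\ell(x)\setminus\Lambda_{\ell-2R}(x)$. By (\ref{fm}) and Markov's
inequality, with probability at least $1-\ell^{-K}/2$ we have
$|\bra x|G|y\ket|\le\ell^Ce^{-\mu|x-y|}$ for all $y\in\Lambda_\ell(x)$. Then
\[
|\psi(x)|\le\ell^{C'}\big(e^{-\mu\ell}|\psi|_{\Lambda_\ell(x)}
+|A\psi|_{\Lambda_\ell(x)}\big).
\]
Fix $\ell\ge\ell_*$ so large that this implies (\ref{good}) for
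$c=\ell^{-\beta}$, with $\tau^{c\ell}/2$ in place of $\tau^{c\ell}$.

Let $\delta>0$. If $\nu$ is weakly close enough to $\nu_0$, the two
distributions can be coupled, independently at each site, so that
$|v_y-v_y'|\le\delta$ with probability at least $1-\delta$. Choose
$\delta\le\min(\tau,q)$ with $\delta\tau^{-\sqrt\ell}\le\tau^{c\ell}/2$ and
$(2\ell+1)^d\delta\le\ell^{-K}/2$. Then $\nu$ satisfies (H2) and
(\ref{init}). \qed

\section{Self-adjoint Operators}\label{sa}

Let $H_\omega=t\Delta+V_\omega$, where $t>0$, $\Delta$ is the adjacency
operator of $\Z^d$, and the $V_\omega(x)$ are i.i.d.\ with distribution $\nu$
supported in $[-V_0,V_0]$. Let $I$ be a compact interval. Localization in $I$
is defined as before, with $e^{-iuH_\omega}$, $u\in\R$, in place of
$U_\omega^n$. For $E\in I$ put $A=H_\omega-E$ and $v_x=V_\omega(x)-E$. We read
(H2) as $\nu\{v:|v-a|\ge\tau\}\ge q$ for all $a\in\R$.

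The equation $A\psi=f$ is a three-term recursion in $x_1$ with leading
coefficient $t$. As in Lemma~\ref{uc}, (H1) and (\ref{bd}) hold for all
$E\in I$, all potentials with values in $[-V_0,V_0]$ and all
$\tau\le(t/C)^4$. Here $C\geq\max(4,2t)$ depends only on $d$, $V_0$, $I$ and an
upper bound on $t$.

\begin{thm}\label{self}
For such $\tau\le1/2$, Theorem~\ref{main} holds for $H_\omega$. Moreover:
\begin{itemize}
\item[(i)] If all atoms of $\nu$ have mass less than $p_*(d)$, then
$H_\omega$ is localized in its whole spectrum for all sufficiently small $t$.
\item[(ii)] If $a$ is an isolated point of $\supp\nu$ with
$\nu(\{a\})<p_c(d)$, there is a finite set $\mathcal X$ such that, for every
compact interval $\mathcal J$ disjoint from $\mathcal X$, $H_\omega$ is
localized in $a+t\mathcal J$ for all sufficiently small $t$.
\item[(iii)] Let $\nu_0$ be non-trivial, and suppose that (\ref{fm}) holds
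under $\nu_0$ for $(H_\omega-E-i\eta)^{-1}$, $E\in I$. Then $H_\omega$ is
localized in $I$ for every $\nu$ on $[-V_0,V_0]$ in a weak neighbourhood of
$\nu_0$.
\end{itemize}
\end{thm}

\begin{proof}
Lemma~\ref{basic}(i) holds because $A^*=A$. Inequality (\ref{green}) follows
from $\bra\psi',A\psi\ket-\bra A'\psi',\psi\ket
=(v_y-v_y')\overline{\psi'(y)}\psi(y)$. In Lemma~\ref{pair}, $\det M_x(E)$ is
a polynomial of degree at most $2\kappa_k$. Unitarity enters nowhere else in
Sections~\ref{proof} and \ref{keyproof}, apart from the spectral theorem, so
the criterion follows.

For (i) and (ii), take $I=[-V_0-1,V_0+1]$ and $\tau=(t/C)^4$, so that
$\tau\ge t^8$ for small $t$. Inequality (\ref{nonres}) holds wherever
$|v_y|\ge\delta$, and at energy $a+tE$ we have $A=t(\Delta-E)$ in the rows of
a cluster. The proof of Theorem~\ref{large} therefore applies, with
$T=\Delta$. For (iii), use $G=(H_\omega-E-i\eta)^{-1}$ in the proof of
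Theorem~\ref{stable}.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{keyproof}

Call the shell $\Sigma_{j+1}$ \emph{clean} if (\ref{good}) holds for all
$x\in\Sigma_{j+1}$ and all $\psi$ supported in $B_{j+1}$. This depends only
on the phases in $B_{j+1}$, and it is true if all sites of the shell are
good. For a clean shell and $\psi$ supported in $B_{j+1}$, (\ref{sum}) and
(\ref{size}) give
\begin{equation}\label{clean}
a_{j+1}(\psi)\le h^{-58}a_j(\psi)+h^3\|A\psi\| .
\end{equation}
We use $h\ge100/\tau$ without comment to absorb constants. Throughout,
$0\le j<N$.

For $\psi$ supported in $B_{j+1}$ with $A\psi=0$ on $B_j$, write
$\psi^-=1_{B_j}\psi$. Since $\ell\ge R$, we have $\psi^-\in\mathcal E_j$.

\begin{lem}\label{mono}
Let $\Sigma_{j+1}$ be clean and let $\mathcal K$ be resonant at level $j+1$.
Then $\psi\mapsto\psi^-$ is injective on $\mathcal K$, and for
$\psi\in\mathcal K$
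\begin{equation}\label{margin}
\|A\psi^-\|\le h\,a_{j+1}(\psi)\le\tfrac\varepsilon2\,a_j(\psi).
\end{equation}
In particular $n_{j+1}\le n_j$.
\end{lem}

\begin{proof}
By (\ref{res}) and (\ref{clean}), $a_{j+1}(\psi)\le h^{-57}a_j(\psi)$. This
gives injectivity and the second inequality. The first follows from
$\|A\psi^-\|\le\|A\psi\|+a_{j+1}(\psi)/\tau$.
\end{proof}

Now fix the phases in $B_j$, and suppose that $n:=n_j\ge1$. Let $\Omega$ be
the set of configurations $\eta$ of phases on $\Sigma_{j+1}$ for which the
shell is clean and $n_{j+1}=n$. For $\eta\in\Omega$, let $\mathcal K(\eta)$
be a subspace of dimension $n$ which is resonant at level $j+1$. The next
lemma says that these subspaces cannot differ much.

\begin{lem}\label{comp}
Let $\eta,\eta'\in\Omega$ and $u\in\mathcal K(\eta)$ with $a_{j+1}(u)=1$.
There is $u'\in\mathcal K(\eta')$ with $a_{j+1}(u')\le h^5$ and the following
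property. If $x\in\Sigma_{j+1}$ and $|u(x)|\ge h^{-9}$, then
$|u'(y)|\ge h^{-3}|u(x)|$ either for $y=x$, or for some
$y\in\Lambda_\ell(x)\cap\Sigma_{j+1}$ with $\eta_y\ne\eta_y'$.
\end{lem}

\begin{proof}
Let $A,A'$ correspond to $\eta,\eta'$. They agree on functions supported in
$B_j$. Choose $u'\in\mathcal K(\eta')$ so that $w=u-u'$ is orthogonal to
$\mathcal K(\eta')$ in $l^2(\Sigma_j)$. Put $b=a_{j+1}(u')$. By
(\ref{margin}), $\|Aw^-\|\le h(1+b)$. We claim that
\begin{equation}\label{ajw}
a_j(w)\le\frac2\varepsilon\,h(1+b)\le h^{32}(1+b).
\end{equation}
If not, then $a_j(w)>0$ and $\|Aw^-\|\le\frac\varepsilon2a_j(w)$. For
$\phi=\psi^-+sw^-$, with $\psi\in\mathcal K(\eta')$ and $s\in\C$,
orthogonality and (\ref{margin}) give
\[
\|A\phi\|\le\tfrac\varepsilon2\big(a_j(\psi)+|s|a_j(w)\big)
\le\varepsilon\,a_j(\phi).
\]
These $\phi$ form a subspace of dimension $n+1$ which is resonant at level
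$j$. This contradicts $n_j=n$ and proves (\ref{ajw}).

Next, $\|A'u\|\le\varepsilon+1/\tau\le h$ and $\|A'u'\|\le\varepsilon b$.
Applying (\ref{clean}) for $\eta'$ to $w$, we get
\[
b-1\le a_{j+1}(w)\le h^{-26}(1+b)+h^3(h+\varepsilon b).
\]
Hence $b\le h^5$, and $|w|\le h^{38}$ on $\Sigma_j\cup\Sigma_{j+1}$.

Finally, apply (\ref{good}) for $\eta$ to $w$ at $x$, using
$Aw=Au-A'u'-(v-v')u'$. Let $\mu$ be the maximum of $|u'(y)|$ over the sites
$y$ allowed in the statement. Then
\[
|w(x)|\le\gamma h^{38}+h\big(\varepsilon+\varepsilon h^5+\mu/\tau\big),
\]
so that $|u(x)|\le\mu+|w(x)|\le h^2\mu+h^{-21}$. For $|u(x)|\ge h^{-9}$ this
gives $\mu\ge h^{-3}|u(x)|$.
\end{proof}

\begin{lem}\label{drop}
Whatever the phases in $B_j$, provided $n_j\ge1$, the complement of $\Omega$
has probability at least $p:=q/(2(2\ell+1)^d)$.
\end{lem}

\begin{proof}
We may assume that $\Omega$ is not empty. Fix $\tilde\eta\in\Omega$ and
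$u\in\mathcal K(\tilde\eta)$ with $a_{j+1}(u)=1$. Since $|\Sigma_{j+1}|\le h$,
there is $x_*\in\Sigma_{j+1}$ with $|u(x_*)|\ge h^{-1}$. Put
$Y=\Lambda_\ell(x_*)\cap\Sigma_{j+1}$. This set has at most $(2\ell+1)^d$
sites and is now fixed.

Let $\eta\in\Omega$. Lemma~\ref{comp}, applied to $\tilde\eta$ and $\eta$,
gives after normalization $\psi\in\mathcal K(\eta)$ and $y\in Y$ with
\[
a_{j+1}(\psi)=1,\qquad|\psi(y)|\ge h^{-9}.
\]
Suppose that $\eta'\in\Omega$ differs from $\eta$ only at $y$.
Lemma~\ref{comp}, applied to $\eta$ and $\eta'$ at $x=y$, gives
$\psi'\in\mathcal K(\eta')$ with
\[
a_{j+1}(\psi')\le h^5,\qquad|\psi'(y)|\ge h^{-12}.
\]
Both $A\psi$ and $A'\psi'$ vanish on $B_j$. So the right side of
(\ref{green}) involves $\psi$ and $\psi'$ only on $\Sigma_{j+1}$, and by
(\ref{res}) it is at most $3\varepsilon h^5$. Therefore
\[
|v_y-v'_y|\le3h^{-30+5+9+12}=3h^{-4}<\tau .
\]
By (H2), if we resample the phase of $\eta$ at $y$, we leave $\Omega$ with
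probability at least $q$.

For $y\in Y$, let $T_y$ be the set of all configurations for which resampling
at $y$ gives a point outside $\Omega$ with probability at least $q$. We have
shown that $\Omega\subset\bigcup_{y\in Y}T_y$. By Fubini's theorem,
$\P(\Omega^c)\ge q\,\P(T_y)$. Thus $1-\P(\Omega^c)\le|Y|\,\P(\Omega^c)/q$, and
$\P(\Omega^c)\ge q/(q+|Y|)\ge p$.
\end{proof}

To conclude, let $X_j=0$ if $\Sigma_{j+1}$ is clean and $n_{j+1}=n_j\ge1$,
and let $X_j=1$ otherwise. This variable depends only on the phases in
$B_{j+1}$. By Lemma~\ref{drop}, given the phases in $B_j$, it equals $1$ with
probability at least $p$. Hence
\[
\E\,2^{-(X_0+\dots+X_{N-1})}\le(1-p/2)^N\le e^{-pN/2}.
\]
On the event of Proposition~\ref{key} the shells $\Sigma_1,\dots,\Sigma_N$
are clean, so Lemma~\ref{mono} gives $m\ge n_0\ge\dots\ge n_N\ge1$. Then
$X_j=1$ only at strict decreases, and $X_0+\dots+X_{N-1}\le m$. By Markov's
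inequality the event has probability at most $2^me^{-pN/2}$. \qed

\begin{thebibliography}{HJS2}
\bibitem[AB]{ab} Aizenman, M., Barsky, D.: Sharpness of the phase transition
in percolation models, {\it Commun. Math. Phys.} {\bf 108}, 489--526 (1987).
\bibitem[ABJ]{abj} Asch, J., Bourget, O., Joye, A.: Dynamical localization of
the Chalker--Coddington model far from transition, {\it J. Stat. Phys.}
{\bf 147}, 194--205 (2012).
\bibitem[AM]{am} Aizenman, M., Molchanov, S.: Localization at large disorder
and at extreme energies: an elementary derivation, {\it Commun. Math. Phys.}
{\bf 157}, 245--278 (1993).
\bibitem[B+]{b} Bucaj, V., Damanik, D., Fillman, J., Gerbuz, V., VandenBoom,
T., Wang, F., Zhang, Z.: Localization for the one-dimensional Anderson model
via positivity and large deviations for the Lyapunov exponent, {\it Trans.
Amer. Math. Soc.} {\bf 372}, 3619--3667 (2019).
\bibitem[BG]{bg} Bourgain, J., Goldstein, M.: On nonperturbative localization
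with quasi-periodic potential, {\it Ann. of Math.} {\bf 152}, 835--879 (2000).
\bibitem[BHJ]{bhj} Bourget, O., Howland, J.S., Joye, A.: Spectral analysis of
unitary band matrices, {\it Commun. Math. Phys.} {\bf 234}, 191--227 (2003).
\bibitem[BK]{bk} Bourgain, J., Kenig, C.: On localization in the continuous
Anderson--Bernoulli model in higher dimension, {\it Invent. Math.} {\bf 161},
389--426 (2005).
\bibitem[C]{ch} Chulaevsky, V.: From fixed-energy localization analysis to
dynamical localization: an elementary path, {\it J. Stat. Phys.} {\bf 154},
1391--1429 (2014).
\bibitem[CKM]{ckm} Carmona, R., Klein, A., Martinelli, F.: Anderson
localization for Bernoulli and other singular potentials, {\it Commun. Math.
Phys.} {\bf 108}, 41--66 (1987).
\bibitem[DK]{dk} von Dreifus, H., Klein, A.: A new proof of localization in
the Anderson tight binding model, {\it Commun. Math. Phys.} {\bf 124},
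285--299 (1989).
\bibitem[DS]{ds} Ding, J., Smart, C.: Localization near the edge for the
Anderson Bernoulli model on the two dimensional lattice, {\it Invent. Math.}
{\bf 219}, 467--506 (2020).
\bibitem[FS]{fs} Fr\"ohlich, J., Spencer, T.: Absence of diffusion in the
Anderson tight binding model for large disorder or low energy, {\it Commun.
Math. Phys.} {\bf 88}, 151--184 (1983).
\bibitem[GK]{gk} Germinet, F., Klein, A.: A comprehensive proof of
localization for continuous Anderson models with singular random potentials,
{\it J. Eur. Math. Soc.} {\bf 15}, 53--143 (2013).
\bibitem[H]{hi} Higuchi, Y.: Coexistence of the infinite $(*)$ clusters: a
remark on the square lattice site percolation, {\it Z. Wahrsch. Verw.
Gebiete} {\bf 61}, 75--81 (1982).
\bibitem[HJS1]{hjs1} Hamza, E., Joye, A., Stolz, G.: Localization for random
unitary operators, {\it Lett. Math. Phys.} {\bf 75}, 255--272 (2006).
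\bibitem[HJS2]{hjs2} Hamza, E., Joye, A., Stolz, G.: Dynamical localization
for unitary Anderson models, {\it Math. Phys. Anal. Geom.} {\bf 12},
381--444 (2009).
\bibitem[HS]{hs} Hamza, E., Stolz, G.: Lyapunov exponents for unitary
Anderson models, {\it J. Math. Phys.} {\bf 48}, 043301 (2007).
\bibitem[I]{i} Imbrie, J.Z.: Localization and eigenvalue statistics for the
lattice Anderson model with discrete disorder, {\it Rev. Math. Phys.}
{\bf 33}, 2150024 (2021).
\bibitem[J]{j} Joye, A.: Fractional moment estimates for random unitary
operators, {\it Lett. Math. Phys.} {\bf 72}, 51--64 (2005).
\bibitem[JSW]{jsw} Joye, A., Schaefer, A., Warzel, S.: Dynamical localization
for general scattering quantum walks, arXiv:2602.12760.
\bibitem[L]{l} Li, L.: Anderson--Bernoulli localization at large disorder on
the 2D lattice, {\it Commun. Math. Phys.} {\bf 393}, 151--214 (2022).
\bibitem[LLZ]{llz} Li, L., Liu, S., Zhang, L.: Localization near the edge for
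the lattice Anderson--Bernoulli model on general dimension, arXiv:2609.30209.
\bibitem[LSZ]{lsz} Liu, S., Shi, Y., Zhang, Z.: Anderson localization for the
hierarchical Anderson--Bernoulli model on $\Z^d$, arXiv:2604.18989.
\bibitem[LZ]{lz} Li, L., Zhang, L.: Anderson--Bernoulli localization on the
three-dimensional lattice and discrete unique continuation principle,
{\it Duke Math. J.} {\bf 171}, 327--415 (2022).
\bibitem[M]{m} Menshikov, M.V.: Coincidence of critical points in percolation
problems, {\it Soviet Math. Dokl.} {\bf 33}, 856--859 (1986).
\bibitem[Z]{z} Zhu, X.: Localization for random CMV matrices, {\it J. Approx.
Theory} {\bf 298}, 106008 (2024).
\end{thebibliography}

\end{document}
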